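# KAM tori in a dense chaotic sea: essential coexistence near every integrable Hamiltonian with two degrees of freedom

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In the expected picture of a nearly integrable system, a nowhere dense set of KAM tori of positive volume is surrounded by a chaotic sea with nonzero Lyapunov exponents and countably many ergodic components. We prove that, with two degrees of freedom, this picture occurs arbitrarily $C^\infty$-close to every integrable system.

### Previous results

Chen, Hu, Pesin and Zhang [CHPZ] constructed a Hamiltonian flow on $\mathbb T^3\times\mathbb R$ with *essential coexistence*. Each energy surface contains an open dense set on which the flow is hyperbolic and Bernoulli, and whose complement has positive volume and zero exponents. Their example is not a small perturbation of a given system. Its regular part consists of periodic orbits, and the authors note that it does not exhibit the KAM phenomenon. Earlier examples with Diophantine tori are volume preserving rather than Hamiltonian; see the survey [CHP].

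Berger and Turaev [BT] obtained positive metric entropy $C^\infty$-close to the identity of the disk. Burago, Chen and Ivanov [BCI] deduced the same near every integrable Hamiltonian; see also [Kl]. These results give a chaotic set of positive measure. They do not make it dense, and they do not determine the dynamics on its complement. Analytic examples of coexistence [Be], and the recent preprints on the entropy of the standard map at large parameters [OA, Sl], concern systems far from integrable.

### New results

Smooth means $C^\infty$. Let $H_0$ be a smooth function on a symplectic $4$-manifold, and let $\Sigma_0=\{H_0=c\}$ be a compact regular level. We call $H_0$ *integrable on $\Sigma_0$* if it has a smooth first integral $I$ near $\Sigma_0$ with $d(I|_{\Sigma_0})\ne0$ almost everywhere. A *KAM torus* is a smooth invariant Lagrangian torus on which the flow is smoothly conjugate to a Diophantine linear flow and all Lyapunov exponents vanish.

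**Theorem A.** *Let $H_0$ be integrable on $\Sigma_0$, and let $\varepsilon>0$. There are a Hamiltonian $H$, arbitrarily $C^\infty$-close to $H_0$, and an open dense invariant set $U\subset\Sigma=\{H=c\}$ such that:*

1. *the Liouville volume of $U$ is less than $\varepsilon$;*
2. *on each connected component of $U$ the flow is Bernoulli and has nonzero exponents almost everywhere, except in the flow direction;*
3. *almost every point of the nowhere dense set $\partial U=\Sigma\setminus U$ lies on a KAM torus.*

*If $H_0>0$ is homogeneous of positive degree for a complete Liouville vector field, then $H$ can be taken homogeneous, with $H/H_0$ close to $1$. The flows on all energy surfaces are then the same up to scaling.*

For example, the conclusion holds for the geodesic flows of Finsler metrics arbitrarily close to the flat torus or the round sphere.

Unlike the set in [CHPZ], our $U$ has infinitely many components. This is unavoidable, because sufficiently many disjoint tori cut a closed $3$-manifold into arbitrarily many pieces. Statement 3 holds almost everywhere rather than everywhere, and its tori include secondary tori inside resonances.

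The main step is the following theorem. Here $\mathbb D$ is the open unit disk. Integrability of maps is defined in §2.

**Theorem B.** *Let $G$ be a smooth, compactly supported, area-preserving diffeomorphism of $\mathbb D$. Arbitrarily $C^\infty$-close to the identity there is another such diffeomorphism $f$, together with $q\ge1$ and an embedding $\psi:\overline{\mathbb D}\to\mathbb D$ of constant Jacobian, such that:*

1. *the disks $f^j\psi(\overline{\mathbb D})$, $0\le j<q$, are disjoint, and $f^q\circ\psi=\psi\circ G$;*
2. *$f$ is integrable on the complement of these disks.*

Statement 1 settles the exact realization problem left open in [BT, §1.4], and the two-dimensional case of a problem in [BGH]. It was known for a dense set of maps [GTS], for certain maps with stochastic islands [BT], for $C^{2+\epsilon}$-small perturbations [FS], and without area preservation [BGH]. Statement 2 lets us repeat the construction infinitely often while controlling almost every orbit.

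**Method and credits.** Amplifying small kicks along a long orbit is an idea of [GTS, BT], and our return maps resemble the plugins of [BGH]. We use slow zones instead of saddles and choose their lengths at random. The kicks then add up to a prescribed map on one small disk and nearly cancel elsewhere. Classical two-frequency averaging makes the remainder integrable. We also use Radon inversion and Strang's symmetric splitting.

Besides textbook facts, we use three results.

- **Katok [Ka].** The closed disk has a smooth area-preserving Bernoulli diffeomorphism with nonzero exponents almost everywhere that is infinitely tangent to the identity on the boundary. We call it the Katok map.
- **Banyaga [Ba].** The kernel of the Calabi homomorphism on the group of compactly supported area-preserving diffeomorphisms of $\mathbb D$ is simple. Consequently this group is generated by time-one maps of compactly supported autonomous Hamiltonians. Indeed, these generate a normal subgroup that meets the kernel nontrivially and takes every Calabi value.
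- **Pesin and Ornstein–Weiss [Pe, OW].** A smooth flow on a compact manifold is Bernoulli with respect to any weakly mixing, absolutely continuous invariant probability whose exponents transverse to the flow are nonzero.

## 2. Preliminaries

Let $\mathbb T=\mathbb R/\mathbb Z$. In area coordinates $(t,z)$ put $X_h=(\partial_zh,-\partial_th)$ and $\{g,h\}=dg(X_h)$. Hamiltonians may depend on time. The flow of $h$ is $\phi_h^s$, and $h$ *generates* $\phi_h=\phi_h^1$. For a function $T$ put $\tau_T(t,z)=(t+T(z),z)$.

We use three standard rules.

- If $\Gamma$ preserves area, then $h\circ\Gamma$ generates $\Gamma^{-1}\phi_h\Gamma$.
- The Hamiltonian $(h-g)\circ\phi_g^s$ has flow $(\phi_g^s)^{-1}\phi_h^s$.
- Products are generated by concatenating Hamiltonians in time. Their sizes add, up to a fixed factor.

Unless a norm is specified, $O(\delta)$ means a bound $C_k\delta$ in every $C^k$ norm in the space variables, uniformly in time. We often use the interpolation inequality
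$$\|h\|_{C^k}\le C\|h\|_{C^0}^{1-k/l}\|h\|_{C^l}^{k/l}$$
on disks, cylinders and half-cylinders.

**Definition.** An area-preserving surface diffeomorphism $f$ is *integrable* on a relatively compact invariant open set $O$ if, for almost every $x\in O$, some invariant $I\in C_c^\infty(O)$ has $dI(x)\neq0$.

Integrability passes to countable unions, up to null sets. It also passes from the return map on a periodic open set with disjoint iterates to the orbit of that set. There are two basic sufficient conditions.

- **(I1)** A function $\mathcal H$, smooth near $\overline O$, is invariant on $O$, takes finitely many values on $\partial O$, and has $d\mathcal H\ne0$ almost everywhere on $O$. Use the functions $\varphi\circ\mathcal H$, with $\varphi$ vanishing near the boundary values.
- **(I2)** Almost all points of $O$ have the same minimal period. Sum small bump functions along orbits.

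We also use the following fact.

- **(G)** For smooth $\mathcal H,\beta$ and all but countably many $\lambda$, we have $d(\mathcal H+\lambda\beta)\ne0$ almost everywhere on $\{d\beta\ne0\}$. Indeed, the exceptional sets for different $\lambda$ are disjoint.

## 3. Making a weak perturbation integrable

We work on the cylinder $\mathbb T\times\mathbb R$, with coordinates $(t,w)$.

**Lemma 1.** *Let $T$, $A$ and $w_0\ge w_1\ge2$ depend on a parameter $\gamma\to0$. Suppose that $T'=O(\gamma)$, that $T=0$ on $[-w_1,w_1]$, and that $A=O(\gamma^3)$ is a Hamiltonian supported in $|w|\le w_0$. Fix $M\geq3$.*

*For small $\gamma$ there is a map $F'=\mathcal N\tau_T\phi_A$, where $\mathcal N$ is generated by an $O(\gamma^M)$ Hamiltonian supported in $|w|\le3w_0$, with an invariant open annulus $\Omega$ with smooth boundary such that:*

1. *$\{|w|\le w_1-1\}\subset\Omega\subset\{|w|<2w_0\}$;*
2. *$F'$ is integrable on $\{|w|<4w_0\}\setminus\overline\Omega$;*
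3. *on $\Omega$ we have $F'=\phi_{\mathcal H}$, where $\mathcal H$ is autonomous, satisfies (I1), and is $O(\gamma^3)$ on $|w|\le w_1-1$.*

**Proof.** Write $\tau=\tau_T$. Reparametrize time so that $A_s$ vanishes near $s=0,1$, and extend it to all $s$ by $A_{s+1}=A_s\circ\tau$. Call functions satisfying this relation *equivariant*, and measure their norms over $0\le s\le1$. An equivariant function has a Fourier expansion
$$\sum_{k,l\in\mathbb Z} A_{kl}(w)\,e^{2\pi i(kt+(kT(w)+l)s)}.$$
Call it *slow* if $A_{kl}(w)=0$ whenever $|kT(w)+l|>\gamma$.

*Averaging.* If $W$ is equivariant, let $\Psi_s$ be the time-one map of the autonomous Hamiltonian $W_s$. This change of variables replaces $A$ by the equivariant Hamiltonian
$$A'_s=A_s\circ\Psi_s-\int_0^1(\partial_sW_s)\circ\phi_{W_s}^u\,du .$$
Since $\Psi_1=\tau^{-1}\Psi_0\tau$, we have $\tau\phi_{A'}=\Psi_0^{-1}\tau\phi_A\Psi_0$.

Suppose $A=Z+B$, where $Z=O(\gamma^3)$ is slow and $B=O(\gamma^j)$ with $j\geq3$. Initially $Z=0$. Choose a real Schwartz function $\xi$ with integral $1$ and Fourier transform supported in $[-1,1]$. Put $\Xi(u)=1_{u\ge0}-\int_{-\infty}^u\xi$, which decreases rapidly. Convolving in $s$, define
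$$\overline B=B*\gamma\xi(\gamma\,\cdot),\qquad W=B*\Xi(\gamma\,\cdot).$$
Then $\overline B$ is slow and $\partial_sW=B-\overline B$. Since
$$\|B_s\circ\tau^m\|_{C^k}\le C_k(1+\gamma|m|)^k\|B_s\|_{C^k},$$
we get $\overline B=O(\gamma^j)$ and $W=O(\gamma^{j-1})$. Hence $A'=Z+\overline B+O(\gamma^{j+2})$.

After finitely many steps we have
$$\Psi^{-1}\tau\phi_A\Psi=\tau\phi_{Z+B},\qquad B=O(\gamma^M),$$
where $Z=O(\gamma^3)$ is slow and $\Psi=\mathrm{id}+O(\gamma^2)$. All supports remain in $|w|\le w_0$. The modes of $Z$ with $|k|>\gamma^{-1/3}$ sum to $O(\gamma^M)$, and we move them into $B$.

*Resonances.* Distinct fractions with denominators at most $\gamma^{-1/3}$ differ by at least $\gamma^{2/3}>4\gamma$. For each such fraction $p/q$ in lowest terms, call the components of
$$\{|T(w)-p/q|<2\gamma,\ |w|<2w_0\}$$
*zones*. The zones are disjoint annuli. On a neighbourhood of the complement of their union, $Z$ depends only on $w$, so $w$ is invariant there.

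In a zone, all modes satisfy $kp+lq=0$. Thus $Z_0$ is $1/q$-periodic in $t$, and $Z_s=Z_0\circ\phi_h^s$, where $h(w)=\int_0^w(T-p/q)$. Consequently, in that zone,
$$\tau\phi_Z=\tau_{p/q}\circ\phi_{h+Z_0}.$$
This map preserves $h+Z_0$, which is constant on each boundary circle.

Add to $Z$, and subtract from $B$, a term $\lambda\beta(w)$, where $\beta'=1$ on $|w|\le2w_0$ and $\beta$ is supported in $|w|\le3w_0$. By (G), an arbitrarily small $\lambda$ makes (I1) hold in every zone.

Put $F'=\Psi\tau\phi_Z\Psi^{-1}$. Let $\Omega$ be the $\Psi$-image of the zone containing $w=0$, whose fraction is $0/1$, and put $\mathcal H=(h+Z_0)\circ\Psi^{-1}$. Statements 1–3 follow. Finally, $\mathcal N$ is a conjugate of $\phi_{Z+B}^{-1}\phi_Z$ by a map with bounded derivatives that preserves $|w|\le3w_0$. So it has the required Hamiltonian. ∎

## 4. A track with slow zones

Fix $r\ge1$. In §§4–6 we prove Theorem B with $f$ arbitrarily $C^r$-close to the identity, which suffices. Let $S$ be a large integer, and put
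$$n=S^8,\quad N=S^{42},\quad \Delta=S/N,\quad \sigma_0=S^{-51(r+1)},\quad \rho=\sigma_0^{r+2}.$$
Constants never depend on $S$.

### Cells

Consider the Hamiltonian
$$H(x,y)=(1-\beta(x))\,y+\beta(x)\left(\rho^2y+\tfrac13y^3\pm\rho^3\right).$$
A *slow zone* is an $x$-interval made of three parts: a transition of length $1$ where $\beta$ rises from $0$ to $1$, a plateau where $\beta=1$, and a transition of length $1$ back to $0$. The transition profiles are fixed, and constant near their ends.

A *cell* consists of a slow zone with sign $+$, a slow zone with sign $-$, and a *gate* of length $1$ where $H=y$. Everywhere $\dot x=H_y\ge\rho^2$.

Define $\Theta(v)=1/(1+y^2)$, where $y+y^3/3=v$. This function is even, has bounded derivatives, tends to $0$ at infinity, and has $\Theta'<0$ on $(0,\infty)$. Suppose the plateaus have lengths $\ell_\pm$. At energy $H=\rho^3v$, the travel time between consecutive gate centres is
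$$\rho^{-2}\big[\ell_+\Theta(v-1)+\ell_-\Theta(v+1)+R(v)\big],$$
where $R$ accounts for the transitions and the gate.

The function $R$ is even, because $(y,H)\mapsto(-y,-H)$ interchanges the two signs. Its derivatives are bounded independently of $\rho$. Indeed, $|\partial_y^jH_y|\le2\rho^{-j}H_y$, and differentiation with respect to energy is $H_y^{-1}\partial_y$. So the $k$-th energy derivative of $1/H_y$ is at most $C_k\rho^{-2-3k}$.

Put
$$P(v)=\Theta(v-1)-\Theta(v+1),\qquad Q(v)=\Theta(v-1)+\Theta(v+1).$$
Then $P$ is odd, vanishes only at $0$, and has $P'(0)>0$. The function $Q$ is even and tends to $0\neq Q(0)$ at infinity. Therefore, for some $c>0$,
$$|P(v)|+|Q(v)-Q(0)|\ge c\min(|v|,1).\tag{1}$$

### Blocks

A *block* consists of $2N+1$ cells. In its first $i$ cells, the total length of the plateaus with sign $\pm$ is $b_i\pm a_i$. We require
$$a_i=a_{2N+1-i}\in[-\tfrac N2+i-1,\,-\tfrac N2+i]\quad(1\le i\le N),$$
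$$b_i\in[N+3i,\,N+3i+1]\quad(1\le i\le2N),$$
and $a_{2N+1}=0$, $b_{2N+1}=9N$. Every such choice gives nonnegative plateau lengths. A block has length at most $30N$.

Measure time in units of $\sigma\in[\sigma_0,2\sigma_0]$, and put
$$L=\sigma^{-1}\rho^{-2},\qquad \kappa=\frac{\Delta}{LP'(0)},\qquad z_0=\frac1{\rho^3\kappa},\qquad z=z_0H.$$
For large $S$ we have $\kappa\le N^{-6}$ and $\rho^{-3}\le z_0\le S^{C(r)}$.

The time from the centre of the gate preceding the block to the centre of its $i$-th gate is
$$T_i(z)=L\big[a_iP(\kappa z)+b_iQ(\kappa z)+iR(\kappa z)\big].$$
Put $T_0=0$. The function $T_{2N+1}$ is the same for all blocks. Choose $\sigma$ so that $T_{2N+1}(0)$ is an integer.

Write $u_i=T_i-T_i(0)$ and $c_i=\Delta a_i$. Since $Q$ and $R$ are even,
$$u_i(0)=0,\qquad u_i'(0)=c_i,\qquad |u_i^{(k)}|\le C_kS\kappa^{k-1}\quad(k\ge1).\tag{2}$$
From now on $\tau$ denotes the cylinder map $\tau_{-T_{2N+1}}=\tau_{-u_{2N+1}}$. By (2), $\tau=\mathrm{id}+O(S\kappa)$ on $|z|\le3$.

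### Kicks

A *kick* is a cylinder map generated by a Hamiltonian $h(t,z)$ supported in $|z|\le3z_0$ and satisfying
$$|\partial_t^j\partial_z^kh|\le z_0^{-k}\qquad(j+k\le r+1).$$
Assign a kick $\Phi_i$ to each gate. The *output* of cell $i$ is $\Phi_i\circ\tau_{-(T_i-T_{i-1})}$. Outputs of consecutive cells and blocks are composed in order.

**Lemma 2.** *Let $F$ be the output of a sequence of blocks of total length $\ell\le S^{51}$. Suppose $F$ preserves a closed disk $D\subset(0,1)\times(-1,1)$ and is integrable on $\{|z|<4z_0\}\setminus D$. Then statements 1 and 2 of Theorem B hold for $F|_D$, with $\|f-\mathrm{id}\|_{C^r}\le CS^{-51}$.*

**Proof.** Join the blocks cyclically, so that $x\in\mathbb R/\ell\mathbb Z$. Choose $\varphi$ equal to the identity on $[-4,4]$ and locally constant outside $[-5,5]$. The map $f_0=\phi^\sigma_{\varphi(H)}$ is supported in $|y|\leq6$ and is $O(\sigma)$-close to the identity.

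In a gate with centre $x_i$, use the coordinates $t=(x-x_i)/\sigma$ and $z=z_0y$. For $|z|\le4z_0$, the map $f_0$ is $(t,z)\mapsto(t+1,z)$.

Lift the Hamiltonian of $\Phi_i$ to $t\in\mathbb R$, and multiply it by a fixed cutoff equal to $0$ for $t\le-6$ and to $1$ for $t\ge-5$. Let $\Psi_i$ be the resulting time-one map. It changes $t$ by at most $1/z_0$. It is the identity for $t\le-6$ and a lift of $\Phi_i$ for $t\ge-4$.

Replace $f_0$ in this gate by $\Psi_if_0\Psi_i^{-1}$. A lift of $\Phi_i$ commutes with unit translation, so this changes $f_0$ only where $-8\le t\le-2$ and $|y|\le3$. Doing this in every gate defines $f$.

In the coordinates $(x,y)$, the Hamiltonian of $\Psi_i$ acquires the factor $\sigma/z_0$. Its $C^{r+1}$ norm is at most $C\sigma^{-r}/z_0\le C\sigma$. Hence $\|f-\mathrm{id}\|_{C^r}\le C\sigma$.

Every orbit in $\{|H|<4\}$ travels around the track and meets the strip $0\le t<1$ of each gate once per circuit. Identify these strips with the cylinder. By construction, passage from one strip to the next is the output of the cell. So the first return map to the last strip is $F$.

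Since $D=F(D)$ lies in the interior of this strip, the return time is locally constant on $D$, and hence constant. This gives statement 1.

A smooth $F$-invariant function extends along orbits to an $f$-invariant function. Near the closed strip, the extension is the periodic lift of the original function. It is therefore smooth there, and hence everywhere. This gives integrability on $\{|H|<4\}$ outside the orbit of $D$. On $3<|H|<5$ the function $H$ is invariant, and on $|H|>5$ the map is the identity.

Finally, replace $x$ by $x/\ell$, embed $\mathbb T\times[-7,7]$ in $\mathbb D$ by a fixed map of constant Jacobian, and extend by the identity. The $C^r$ distance to the identity becomes at most $C\ell^r\sigma\le CS^{-51}$. ∎

## 5. What one block can do

A Hamiltonian has *size $(\delta,\Lambda)$* if it is supported in $|z|\le z_0$ and, for all $j,k$,
$$|\partial_t^j\partial_z^kh|\le C_{jk}\delta\Lambda^k\ \text{ everywhere},\qquad |\partial_t^j\partial_z^kh|\le C_{jk}\delta\ \text{ on }|z|\le2.$$
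We use the same term for the map it generates.

**Lemma 3.** *Let $K=O(1)$ be autonomous and supported in $|z|\le1$, with $\int_{\mathbb T}K(t,z)\,dt=0$ for all $z$. It may depend on $S$. Let $0<\mu\le S^{-8}$. For large $S$ there is a block, with trivial last kick, whose output is*
$$\tau\circ\phi_K^\mu\circ\mathcal E,\qquad \mathcal E\text{ of size }(\mu S^{-13},S).$$

**Proof.** *Step 1: the kicks.* Write $K=\sum_{k\ne0}K_k(z)e^{2\pi ikt}$, and let $\widehat K_k$ be the Fourier transform of $K_k$. Set
$$V(c,t)=\sum_{k\ne0}|k|\,\widehat K_k(-kc)\,e^{2\pi ikt}.$$
This function is real and has zero mean in $t$. All its derivatives decrease rapidly in $c$, uniformly in $S$. Fourier inversion gives
$$K(t,z)=\int_{\mathbb R}V(c,t-cz)\,dc.\tag{3}$$

Fix $\chi$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. At gate $i\le2N$ use the Hamiltonian
$$\tfrac12\mu\Delta\,\chi(z/z_0)\,V(c_i,t+T_i(0)).$$
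It generates a kick for large $S$. The output of the block is $\tau\circ W_\mu$, where
$$W_\nu=\phi_{h_{2N}}^\nu\circ\dots\circ\phi_{h_1}^\nu,\qquad h_i=\tfrac12\Delta\,\chi(z/z_0)\,V(c_i,t-u_i(z)).$$
Put $\delta_i=\Delta(1+|c_i|)^{-2}$, so that $\sum\delta_i\le C$. By (2), $h_i$ has size $(\delta_i,S)$, and $h_i=O(\delta_i)$ on $|z|\le N^2$.

*Step 2: random lengths.* Choose $a_1,\dots,a_N,b_1,\dots,b_{2N}$ independently and uniformly in their intervals. At a fixed point $(t,z)$, the variables $h_1,\dots,h_N$ are independent and bounded by $CS/N$. The same is true of $h_{N+1},\dots,h_{2N}$. By Hoeffding's inequality, a given partial sum differs from its expectation by more than $N^{-1/3}$ with probability at most
$$4\exp(-cN^{1/3}/S^2)=4\exp(-cS^{12}).$$
The partial sums are $CS$-Lipschitz and supported in $|z|\le z_0\le S^{C(r)}$. Take a union bound over all partial sums and over a grid of mesh $N^{-2}$. It gives a choice of lengths for which
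$$\Big|\sum_{i\le j}(h_i-\mathbb Eh_i)\Big|\le CN^{-1/3}\quad\text{everywhere, for all }j\le2N.\tag{4}$$
We claim that, for this choice,
$$\Big\|\sum_ih_i-K\Big\|_{C^0}\le CS^{-14},\qquad \Big\|\sum_{i<j}\{h_i,h_j\}\Big\|_{C^0}\le CS^{-6}.\tag{5}$$

*Step 3: proof of (5) for $|z|\le N^2$.* Put $h_i^0=\frac12\Delta V(c_i,t-c_iz)$. By (2) and $S\kappa N^4\le1/N$, we have $\|h_i-h_i^0\|_{C^1}\le C\delta_i/N$ in this region. Moreover,
$$\mathbb E\sum_ih_i^0=\int_{-S/2}^{S/2}V(c,t-cz)\,dc.$$
Together with (3), (4) and the decay of $V$, this proves the first bound.

Since $h_i^0=h_{2N+1-i}^0$, antisymmetry gives $\sum_{i<j}\{h_i^0,h_j^0\}=0$. This proves the second bound.

*Step 4: proof of (5) for $|z|\ge N^2$.* Here $K=0$. For fixed $z$, the phase $u_i$ is an affine function of $(a_i,b_i)$. By (1), one of its two coefficients has modulus at least $cL\kappa N^2\ge c'SN$.

The function $V$ has a periodic primitive in $t$ with bounded derivatives. Integrating by parts in the variable with the large coefficient gives $|\mathbb Eh_i|\le C\Delta/(SN)$. By (4), every partial sum of the $h_i$ is therefore at most $CN^{-1/3}=CS^{-14}$ in modulus.

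In the coordinates $(t,Sz)$ these partial sums are bounded in $C^2$. By interpolation, their first derivatives in these coordinates are at most $CS^{-7}$. Hence
$$\Big|\sum_j\Big\{\sum_{i<j}h_i,\,h_j\Big\}\Big|\le CS\cdot S^{-7}\sum_j\delta_j\le CS^{-6}.$$

*Step 5: the composition.* The isotopy $W_\nu$, $0\le\nu\le\mu$, has Hamiltonian
$$A_\nu=\sum_ih_i\circ\big(\phi_{h_{2N}}^\nu\circ\dots\circ\phi_{h_{i+1}}^\nu\big)^{-1}.$$
In the coordinates $(t,Sz)$, with time $S\nu\le1$, the $i$-th vector field is $O(\delta_i)$. By Gronwall's inequality, all the partial compositions have uniformly bounded derivatives in $(S\nu,t,Sz)$.

The same argument applies in the unscaled coordinates to orbits starting in $|z|\le2$, which remain in $|z|\le3$. Thus $A_\nu$ has size $(1,S)$, and $|\partial_\nu^2A_\nu|\le CS^2$.

We have $A_0=\sum h_i$ and $\partial_\nu A_\nu|_{\nu=0}=-\sum_{i<j}\{h_i,h_j\}$. Taylor's formula and (5) give
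$$\|A_\nu-K\|_{C^0}\le C(S^{-14}+\mu S^{-6}+\mu^2S^2)\le CS^{-14}.$$
Interpolate in the coordinates $(t,Sz)$ on the whole cylinder, and in $(t,z)$ on $|z|\le2$. This shows that $A_\nu-K$ has size $(S^{-13},S)$.

The isotopy $\phi_K^{-\nu}W_\nu$ has Hamiltonian $(A_\nu-K)\circ\phi_K^\nu$, which has the same size. It runs for time $\mu$, and its endpoint is $\mathcal E$. ∎

## 6. Proof of Theorem B

Let $D_*$ and $D_{**}$ be the closed disks in the cylinder with centre $(\frac12,0)$ and radii $\frac15$ and $\frac1{10}$.

Write $G=\phi_{g_m}\cdots\phi_{g_1}$ with compactly supported autonomous Hamiltonians. In the interior of $D_{**}$ choose disjoint closed disks $D_0,\dots,D_m$ that are horizontal translates of each other. Transport $G$ and its factors to $D_0$ by a similarity.

Let $\widetilde g_j$ be the translate of $g_j$ to $D_j$, and put $K_j=g_j-\widetilde g_j$. Each $K_j$ has zero mean in $t$. The map
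$$\widehat G=\phi_{K_m}\cdots\phi_{K_1}$$
equals $G$ on $D_0$, equals $\phi_{-\widetilde g_j}$ on $D_j$, and is the identity elsewhere.

Let $M$ be a large integer, to be fixed in terms of $r$ alone. We use $mn+M$ blocks. Their total length is at most $S^{51}$ for large $S$.

### Step 1: approximation on the whole cylinder

Cut off the Hamiltonian $-\int_0^zu_{2N+1}$ of $\tau$ between $|z|=2$ and $|z|=3$. This writes $\tau$ as the product of a map of size $(S\kappa,1)$ and a twist $\overline\tau=\tau_{\overline u}$. Here $\overline u=0$ on $|z|\le2$ and $\overline u'=O(S)$. In particular, $\overline\tau$ commutes with the flows of all the $K_j$.

For each $K_j$ in turn, use $n$ blocks from Lemma 3 with $\mu=1/n$. Each output has the form $\overline\tau\phi_{K_j}^{1/n}\mathcal E$, with $\mathcal E$ of size $(S^{-21},S)$.

In the product of these outputs, move all factors $\overline\tau$ to the left and all factors $\phi_{K_j}^{1/n}$ to the right. Each error is conjugated by a map that preserves $|z|\le2$ and has bounded derivatives there. Outside that region, the conjugating map is a twist with derivatives $O(nS)=O(S^9)$. Each error therefore acquires size $(S^{-21},S^9)$.

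Let $Y_j$ denote the output of the first $mn+j$ blocks, and put
$$F_j=\tau^{M-j}\,Y_j\,\widehat G^{-1},\qquad \mu_j=S^{-13(j+1)}.$$
Adding the sizes of the errors proves the case $j=0$ of the following assertion:
$$F_j=\overline\tau^{\,mn+M}\mathcal E_j\ \text{ with $\mathcal E_j$ of size }(S^{-13},S^9),\qquad F_j=\mathrm{id}+O(\mu_j)\ \text{ on }D_*.\tag{6}$$

### Step 2: improving the error on the disk

Suppose (6) holds for some $j<M$. Write $F_j=\mathrm{id}+\mu_jv$ on $D_*$. Area preservation gives $\operatorname{div}v=-\mu_j\det Dv=O(\mu_j)$. Integrating $v_1dz-v_2dt$ along radii therefore gives a function $K=O(1)$ on $D_*$ with $X_K=v+O(\mu_j)$.

Extend $K$, with bounded derivatives of all orders, to a function supported in the concentric disk of radius $0.24$. Subtract its translate by $\frac12$ in $t$. The new $K$ has zero mean in $t$ and is unchanged on $D_*$.

Take the next block from Lemma 3, applied to $-K$ and $\mu_j$. Then $F_{j+1}=WF_j$, where
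$$W=\tau^{M-j}\,\phi_{-K}^{\mu_j}\,\mathcal E\,\tau^{j-M}.$$
The map $W$ has size $(\mu_j,S)$. Moving $\overline\tau^{\,mn+M}$ to the left gives the first half of (6) for $j+1$.

On $|z|\le2$, conjugation by $\tau^{M-j}$ changes the Hamiltonian $-\mu_jK$ by $O(\mu_jS\kappa)$. Hence $W=\mathrm{id}-\mu_jX_K+O(\mu_jS^{-13})$ on $|z|\le1$. This gives the second half.

The output of the complete track is now $F_M\widehat G$, and $F_M$ satisfies (6).

### Step 3: the exact correction

Put $w=S^{10}z$ and $\gamma=1/S$. This change of coordinates multiplies Hamiltonians by $S^{10}$. By (6), $F_M$ satisfies the hypotheses of Lemma 1, with $w_0=S^{10}z_0$ and $w_1=2S^{10}$. Let $F'=\mathcal NF_M$, $\Omega$ and $\mathcal H$ be given by that lemma.

In the coordinates $(t,w)$ we have $|F'(x)-x|\le CS^{10-M}$ on $D_*$. Along an orbit of $X=X_{\mathcal H}$ starting at $x\in D_*$, we have $\frac d{ds}X=DX\cdot X$ with $|DX|\le C\gamma^3$ for $0\le s\le1$. It follows that $|F'(x)-x|\ge\frac12|X(x)|$. Thus $|d\mathcal H|\le CS^{10-M}$ on $D_*$.

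Return to the coordinates $(t,z)$. Let $\mathcal H_0$ be the corresponding Hamiltonian, normalized to vanish at the centre of $D_*$. On $D_*$ its $C^0$ norm is at most $CS^{10-M}$, and its $C^k$ norm is at most $C_kS^{10k}$. Interpolation gives
$$\|\mathcal H_0\|_{C^{r+1}(D_*)}\le CS^{10r+15-M/2}.\tag{7}$$

Choose a cutoff $\chi_*$ equal to $1$ on $D_{**}$ and supported in the interior of $D_*$. Choose a smooth radial function $\beta$ that vanishes outside $D_*\setminus D_{**}$ and has $d\beta\ne0$ almost everywhere in that annulus. Set
$$\mathcal H_1=(1-\chi_*)\mathcal H_0+\lambda\beta,$$
with $\lambda$ arbitrarily small and chosen by (G). Let $F''$ equal $\phi_{\mathcal H_1}$ on $\Omega$ and $F'$ elsewhere. Then $F''$ is the identity on $D_{**}$. By (I1) and Lemma 1, it is integrable on $\{|z|<4z_0\}\setminus D_{**}$.

In the same way, use (G) to perturb each $\widetilde g_j$ arbitrarily little inside $D_j$, so that (I1) holds in the interior of $D_j$. This replaces $\widehat G$ by a map $\widehat G'$. The map $F=F''\widehat G'$ equals $G$ on $D_0$ and is integrable on $\{|z|<4z_0\}\setminus D_0$.

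It remains to realize $F$ as an output. We have
$$F=\Phi\circ F_M\widehat G,\qquad \Phi=(\widehat G'\widehat G^{-1})\circ(\phi_{\mathcal H_1}\phi_{\mathcal H_0}^{-1})\circ\mathcal N.$$
The middle factor is generated by $(\mathcal H_1-\mathcal H_0)\circ\phi_{\mathcal H_0}^{s-1}$. Near $D_*$, the flow of $\mathcal H_0$ has bounded derivatives in $(t,w)$. By (7) and Lemma 1, $\Phi$ therefore has a Hamiltonian supported in $|z|\le3z_0$ with $C^{r+1}$ norm at most $C_MS^{C(r)-M/2}$.

Recall that $z_0\le S^{C(r)}$. Neither exponent $C(r)$ depends on $M$. Fix $M$ large, and then take $S$ large. The norm is then less than $z_0^{-r-1}$, so $\Phi$ is a kick. Place it at the unused last gate. The output becomes $F$, and Lemma 2 proves Theorem B. ∎

## 7. Coexistence for maps

A *small perturbation of $f$ in $O$* is a map $f\circ\phi_k$, where $k$ vanishes with all its derivatives outside $O$ and can be taken arbitrarily $C^\infty$-small in space and time. A countable composition of such perturbations is again one if their sizes decrease fast enough. By the usual generating function construction, the maps in Theorem B are small perturbations of the identity in $\mathbb D$.

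An *island* is the union of the interiors of a cycle of disjoint closed disks whose return map is conjugate, with constant Jacobian, to the Katok map.

A *KAM circle* is a circle $\{I=I_0\}$, in area coordinates $(\theta,I)$, along which some $f^q$ agrees to infinite order with $(\theta+\alpha(I),I)$, where $\alpha(I_0)$ is Diophantine and $\alpha'(I_0)\ne0$. Its Lyapunov exponents vanish.

**Theorem C.** *Let $f_0$ be integrable on $O$, and let $\varepsilon>0$. Some small perturbation of $f_0$ in $O$ has countably many disjoint islands whose union $U$ is dense in $O$ and has area less than $\varepsilon$, and almost every point of $O\setminus U$ lies on a KAM circle.*

A *band* is a cycle of disjoint open annuli $A,\dots,f^{q-1}A$ such that $f^q(\theta,I)=(\theta+\alpha(I),I)$ in area coordinates on $A=\mathbb T\times J$ extending past $\overline A$. It is *twisted* if $\alpha'\ne0$ almost everywhere. In that case preimages of null sets under $\alpha$ are null, so almost all its circles are KAM circles.

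**Lemma 4.** *If $f$ is integrable on $O$, then, after a small perturbation in $O$, countably many disjoint twisted bands in $O$ cover almost all of $O$.*

**Proof.** Choose countably many invariant functions $I_j\in C_c^\infty(O)$ whose sets of regular points cover almost all of $O$. Put $\mathcal I=\sum\lambda_jI_j$, with independent random coefficients, uniform in sufficiently small intervals. By Fubini's theorem, almost surely $d\mathcal I\ne0$ almost everywhere on $O$.

By Sard's theorem, the critical values of $\mathcal I$, together with $0$, form a compact null set. Its preimage in $O$ is null. Divide its complement, up to a countable set, into intervals whose closures avoid it. The preimage of each interval is a finite union of annuli, which $f$ permutes. Action-angle coordinates exhibit their cycles as bands.

In each band, perturb by a Hamiltonian $\lambda\beta(I)$, where $\beta$ is flat at the ends of $J$ and $\beta''\ne0$ almost everywhere. This replaces $\alpha$ by $\alpha+\lambda\beta'$. By (G), an arbitrarily small $\lambda$ makes the band twisted. ∎

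**Lemma 5.** *Let an open set $\mathcal O$ meet a twisted band. There are a sub-band $B'$ of arbitrarily small area and a small perturbation in $B'$ with an island $V$ such that $V$ meets $\mathcal O$, $\overline V\subset B'$, and the map is integrable on $B'\setminus\overline V$.*

**Proof.** We may assume that $\mathcal O$ meets $A$, and work with the return map. Choose $(\theta_0,I_0)\in\mathcal O$ with $\alpha'(I_0)\ne0$ and $\alpha(I_0)=p/m$ in lowest terms. On a thin annulus $A'$ around $I=I_0$, the return map is $\tau_{p/m}\phi_h$, where
$$h(I)=\int_{I_0}^I(\alpha-p/m)=\pm\tfrac12Y(I)^2,$$
and $h''$ and $Y'$ do not vanish on $\overline{A'}$. The functions $X=(\theta-\theta_0)/Y'(I)$ and $Y$ are area coordinates near $(\theta_0,I_0)$.

Choose $\beta\in C_c^\infty(A')$ that is $1/m$-periodic in $\theta$ and equals $\pm X^2/2$ near $(\theta_0,I_0)$, with the same sign as in $h$. For a large integer $k$ put
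$$\lambda=\frac{2\pi}{mk},\qquad \mathcal H=h+\lambda^2\beta.$$
Replace the return map by $g=\tau_{p/m}\phi_{\mathcal H}$, which preserves $\mathcal H$. Since $\partial_I^2\mathcal H\ne0$, the critical set of $\mathcal H$ is null.

Take a small ellipse $\{Y^2+\lambda^2X^2<\delta\}\subset\mathcal O$. The map $g$ permutes its $m$ translates, and $g^m$ acts on it as a rotation of order $k$. Choose a small closed disk $D$ in the ellipse whose first $mk$ iterates are disjoint. The return map to $D$ is the identity. Outside the orbit of $D$, the map is integrable: use (I2) inside the ellipses and (I1) outside them.

Let $G$ be the Katok map on the disk of radius $\frac12$, extended by the identity. Perturb in $D$ by the map that Theorem B provides for $G$. This creates the island. The rest is integrable, by statement 2 of Theorem B and by (I2) on the annulus where $G$ is the identity. ∎

**Proof of Theorem C.** Apply Lemma 4. Let $(\mathcal O_j)_{j\geq1}$ be a basis of nonempty open subsets of $O$. Inductively, almost all of $O$ is covered by finitely many islands and countably many twisted bands, all disjoint.

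If $\mathcal O_j$ meets an existing island, do nothing at step $j$. Otherwise it meets a band. Apply Lemma 5 in a sub-band $B_j'$ of area less than $\varepsilon2^{-j}$, creating an island $V_j$. Then apply Lemma 4 in $B_j'\setminus\overline V_j$. Keep the other bands and the two remaining parts of the divided band.

Choose the perturbations so small that they converge to a small perturbation $f$ of $f_0$. Islands are never changed after their creation. Their union $U$ is open and dense, and has area less than $\varepsilon$.

By the Borel–Cantelli lemma, almost every $x\notin U$ lies in only finitely many $B_j'$. Almost every such $x$ also lies, at every stage, on a KAM circle of a band. Each $B_j'$ is a union of whole cycles of such circles. So, from some stage on, every perturbation is infinitely tangent to the identity along the cycle of circles through $x$. That circle is therefore a KAM circle of $f$. ∎

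## 8. Coexistence for flows

We first give a criterion for weak mixing. The argument is the classical one for contact flows; compare [KB].

**Lemma 6.** *Let $g$ be the Katok map, let $\lambda$ be a primitive of the area form, and let $da=g^*\lambda-\lambda$. Let $\varrho$ be smooth. Among the positive roof functions $\varrho+\epsilon a$, at most one gives a suspension flow that is not weakly mixing. If $\varrho$ is constant, the only possible exception is $\epsilon=0$.*

**Proof.** Pesin theory [Pe, BP] provides a compact set of positive area with a product structure given by continuous families of local stable and unstable curves. These curves contract at a uniform exponential rate, in forward and backward time respectively. By absolute continuity, area on this set is equivalent to a product of two nonatomic measures.

Consider quadrilaterals $\Gamma$ with vertices in this set and with alternating stable and unstable sides. They carry the natural product measure. For a smooth function $\varphi$, assign to a stable or an unstable side from $x$ to $y$ the number
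$$\sum_{j\ge0}\big(\varphi(g^jy)-\varphi(g^jx)\big)\qquad\text{or}\qquad-\sum_{j\ge1}\big(\varphi(g^{-j}y)-\varphi(g^{-j}x)\big),$$
respectively. Let $\mathcal T_\varphi(\Gamma)$ be the sum over the four sides. It is linear in $\varphi$, continuous in $\Gamma$, and tends to $0$ as $\Gamma$ shrinks to a point.

For $\varphi=a$ the series telescope, giving $\mathcal T_a(\Gamma)=-\oint_\Gamma\lambda$. Up to sign this is the enclosed area, so it is nonzero for nondegenerate $\Gamma$. Fix nondegenerate quadrilaterals $\Gamma_k$ in the support of the product measure that shrink to a point.

Suppose the suspension with roof $\varphi$ is not weakly mixing. It is ergodic, so $u\circ g=e^{i\xi\varphi}u$ for some $\xi\ne0$ and some measurable $u$ with $|u|=1$. By Lusin's theorem, $u$ is continuous on a compact set of relative measure greater than $\frac12$. Any two typical points visit this set simultaneously infinitely often, in both time directions.

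It follows that, along a side with typical endpoints, $u(y)/u(x)$ is the exponential of $-i\xi$ times the assigned number. Hence $\xi\mathcal T_\varphi\in2\pi\mathbb Z$ almost everywhere, and by continuity on the whole support. Therefore $\mathcal T_\varphi(\Gamma_k)=0$ for all large $k$.

Since $\mathcal T_a(\Gamma_k)\ne0$, this holds for at most one function $\varphi=\varrho+\epsilon a$. If $\varrho$ is constant, it forces $\epsilon=0$. ∎

**Proof of Theorem A.** By the theorems of Sard and Liouville–Arnold, almost all of $\Sigma_0$ is covered by countably many disjoint invariant open sets $\Pi_i\cong\mathbb T^2\times J_i$. We may assume that near each $\overline\Pi_i$ there are action-angle coordinates with $\dot\theta_2>0$. The annulus $A_i=\Pi_i\cap\{\theta_2=0\}$ is a cross-section of $\Pi_i$, with an integrable return map $f_i$. Theorem C gives a perturbation $f_i\phi_{k_i}$.

Take a symplectic flow box starting at $A_i$, with coordinates $(s,E,x)$, where $E=H_0-c$ and $s$ is flow time. Reparametrize $k_i$ so that its time support lies inside the box. Replace $\{E=0\}$ there by
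$$\{E+k_i(s,x)=0\}.$$
The characteristics of this hypersurface satisfy $dx/ds=X_{k_i}$, so the return map becomes $f_i\phi_{k_i}$.

In a fixed collar of $\Sigma_0$ with normal coordinate $H_0-c$, the new hypersurface is the graph of a small function $\eta_i$ that vanishes with all derivatives outside $\Pi_i$. Choose the $k_i$ so small that $\eta=\sum\eta_i$ is smooth and arbitrarily small. Put $H=H_0-\chi(H_0-c)\eta$, where $\chi$ is a fixed cutoff equal to $1$ near $0$. Then $\Sigma=\{H=c\}$ is the graph of $\eta$. Over each $\Pi_i$, the flow is a suspension of $f_i\phi_{k_i}$ with a smooth roof.

Let $U$ be the union of the suspensions of all the islands. It is open and dense. Choosing the areas in Theorem C small enough gives statement 1.

Each KAM circle suspends to a smooth invariant torus with zero exponents. This torus is Lagrangian, because it lies in $\Sigma$ and is tangent to the flow. A smooth roof over a Diophantine rotation is smoothly cohomologous to a constant, so the torus is a KAM torus. This gives statement 3, and the argument is unaffected by smooth time changes.

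The components of $U$ are solid tori. On the $j$-th one, the flow is a suspension of the Katok map with a smooth roof $\varrho_j$. It is therefore ergodic and has nonzero transverse exponents almost everywhere. It remains to arrange weak mixing.

The function $a_j$ of Lemma 6 can be chosen to vanish to infinite order on the boundary of the disk, since the Katok map is infinitely tangent to the identity there. In a short flow box over that disk put $\vartheta_j=a_j(x)\beta_j(s)$, where $\beta_j$ is a bump function with integral $1$, and extend it by zero. Let $\vartheta=\sum\epsilon_j\vartheta_j$, extended off $\Sigma$ through the collar. Replace $H$ by
$$c+\frac{H-c}{1+\vartheta}.$$
This keeps $\Sigma$ and its orbits, and replaces $\varrho_j$ by $\varrho_j+\epsilon_ja_j$. By Lemma 6, we can choose arbitrarily small $\epsilon_j$ that make every component weakly mixing, and hence Bernoulli. This proves statement 2.

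In the homogeneous case, omit this last modification. Instead let $H$ be the homogeneous function of the same degree as $H_0$ with $\{H=c\}=\Sigma$. On $\Sigma$ the Liouville form $\lambda$ takes a nonzero constant value on $X_H$. So the return map $g$ and the return time $\varrho_j$ satisfy
$$g^*\lambda-\lambda=\lambda(X_H)\,d\varrho_j.$$
Thus $\varrho_j$ is a constant plus a nonzero multiple of $a_j$, and Lemma 6 again gives weak mixing. The Liouville flow identifies the flows on all energy surfaces, up to a constant rescaling of time. ∎
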